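\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\AMC}{\mathsf{AMC}}
\newcommand{\SHAMC}{\Sigma\Pi\Sigma\text{-}\mathsf{AMC}}
\newcommand{\rkp}{\mathrm{rk}_+}
\newcommand{\rkz}{\mathrm{rk}_0}
\newcommand{\Opt}{\mathrm{Opt}}
\newcommand{\dens}{\mathrm{dens}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Nonnegative Rank Bounds at Every Shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
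A proof of a DNF tautology $A$ in Hrube\v{s}' Algebraic Monotone Calculus $\AMC$ is a monotone
computation of $\chi(A)-\epsilon\cdot\chi(1)$, and the prover chooses the shift $\epsilon>0$.
Part \cite{Part26} proved depth-three lower bounds for $\epsilon\geq2^{-\Omega(N)}$, and
quasipolynomial bounds at bounded mixed-product depth for inverse-polynomial $\epsilon$. He
asked for a bound that holds for all $\epsilon$.

We give one. For each $\delta>0$ we construct explicit polynomial-size DNF tautologies in $N$
variables for which a fixed flattening of $\chi(A)-\epsilon\cdot\chi(1)$ has nonnegative rank at
least $2^{N^{1-\delta}}$ for \emph{every} $\epsilon>0$. This gives unconditional lower bounds for
depth-three $\AMC$, and for formulas of mixed-product depth up to $(1-2\delta)\log_2N$. The proof
rescales the rows and columns of a purported factorization and deletes the parts supported on
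locally contradictory assignments. A fixed-point argument makes these two operations compatible.

The same argument shows that an explicit monotone function, unsatisfiability of sparse parity
equations, requires monotone linear programs of weakly exponential size. This answers questions
of Hrube\v{s} and of de Oliveira Oliveira and Pudl\'ak. The bound extends to circuits of strong
monotone linear programming gates with arbitrary real coefficients.
\end{abstract}

\section{Introduction}

Hrube\v{s} \cite{Hrubes20} reduced several lower bound problems to the monotone complexity of a
slightly perturbed easy object. In the matrix version one is given a positive matrix $M$ of small
nonnegative rank and must bound
\begin{equation}\label{eq:goal}
   \min_{\epsilon>0}\ \rkp(M-\epsilon J)
\end{equation}
from below, where $J$ is the all-ones matrix. The minimum is the difficulty. Arguments about
supports see nothing, because $M-\epsilon J$ is positive for small $\epsilon$. Separation by a
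fixed test matrix gives a bound that decays with $\epsilon$, because $M$ itself is easy. We
recall two settings in which \eqref{eq:goal} arises, and then the known bounds.

\paragraph{The Algebraic Monotone Calculus.}
For a DNF $A$ in $N$ variables, $\chi(A)$ is the set-multilinear polynomial whose coefficient at
an assignment is the number of terms satisfied by it. An $\AMC$ certificate for $A$ is a monotone
circuit for $\chi(A)-\epsilon\cdot\chi(1)$, for any $\epsilon>0$. Part \cite{Part26} showed that
the depth-three fragment $\SHAMC$ already simulates Sherali--Adams. He proved that it needs size
$2^{\Omega(N)}$ on lifted Tseitin formulas when $\epsilon\geq2^{-\Omega(N)}$. For the nonnegative
rank of a flattening, which also controls deeper formulas, he obtained $N^{\Omega(\log N)}$ when
$\epsilon\geq N^{-\gamma}$ and $\gamma<1/4$. The restriction on $\epsilon$ matters: he also showed
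that Tseitin formulas on $n$ vertices are hard at constant shift and have polynomial-size
depth-three proofs at shift $2^{-\Theta(n\log n)}$. His first open problem asks for a
superpolynomial depth-three bound uniform in $\epsilon$.

\paragraph{Monotone linear programs.}
For a monotone Boolean function $F$, let $M_+(F)$ count, for an accepted and a rejected input, the
coordinates that are $1$ in the first and $0$ in the second. For this matrix \eqref{eq:goal}
measures the size of a monotone linear program separating the two kinds of inputs
\cite{Hrubes20}. De Oliveira Oliveira and Pudl\'ak \cite{OP19} studied such programs as \emph{weak
MLP gates} and showed that they are stronger than both monotone circuits and monotone span programs
over the reals. An explicit superpolynomial lower bound is requested in
\cite[Open Problem 1]{OP19} and \cite[Open Problem 3]{Hrubes20}.

\paragraph{Shifted matrices in extension complexity.}
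Strong bounds are known when the shift is not too small. G\"o\"os, Jain and Watson \cite{GJW18}
treat lifted Tseitin formulas at $\epsilon=1$. Rothvo\ss{} \cite{Rothvoss17} and Braun and Pokutta
\cite{BP15} treat matchings at constant shift. Chan, Lee, Raghavendra and Steurer \cite{CLRS16} and
Kothari, Meka and Raghavendra \cite{KMR17} lift Sherali--Adams gaps to nonnegative rank. Two recent
preprints reach the stronger measure of positive semidefinite rank: \cite{OpenAI26} for matchings
at fixed shift, and Kothari and Lin \cite{KL26} for constraint satisfaction, with a bound
proportional to the gap. None of these statements gives a superpolynomial bound on
\eqref{eq:goal}.

\subsection{Our contributions}

\subsubsection{A flattening bound uniform in \texorpdfstring{$\epsilon$}{epsilon}}

\begin{theorem}[Informal; Theorem~\ref{thm:main} and Corollary~\ref{cor:amc}]
For every $\delta>0$ there is an explicit family of DNF tautologies $A$ in $N$ variables, with
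$N^{O(1)}$ terms of width $O(\log N)$, and a bipartition of the variables such that the flattening
of $\chi(A)-\epsilon\cdot\chi(1)$ has nonnegative rank at least $2^{N^{1-\delta}}$ for every
$\epsilon>0$. Every $\SHAMC$ proof of $A$ has at least that size, and every formula certificate of
mixed-product depth $\kappa$ has at least $2^{N^{1-\delta}/2^{\kappa}}$ leaves.
\end{theorem}

This settles Problem~1 of \cite[\S5]{Part26}. Our matrix contains a planted matrix of the kind
considered there, so it also settles Problem~4, on small shifts through planting
(Remark~\ref{rem:planted}). No nonnegative rank here exceeds $2^N$, so the exponent is nearly
optimal. For depth three and $\epsilon\geq2^{-\Omega(N)}$, Part's $2^{\Omega(N)}$ remains the
larger bound, and his DNFs have constant width.

The proof uses two estimates for one test matrix. The first is a positivity estimate for well
spread rank-one terms, of the kind developed in \cite{GLMWZ16,KMR17,GPW20}. The second is a norm
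version of Razborov's rank method \cite{Razborov90}, in the lifted form of Pitassi and Robere
\cite{PR17,PR18}. The new step is to normalise a factorization so that both estimates apply to the
same matrix. We combine Sinkhorn scaling \cite{Sinkhorn64} with the deletion of certain terms, and
choose the two together by a fixed-point theorem. After this step $\epsilon$ appears in no
estimate.

\subsubsection{Circuits of linear programs}

\begin{theorem}[Informal; Corollary~\ref{cor:mlp}]
For every $\delta>0$ there is a constant $K$ with the following property. Let $F$ be the monotone
function that accepts the unsatisfiable sets of $K$-variable parity equations in $m$ unknowns. For
infinitely many $m$, both $\min_{\epsilon>0}\rkp(M_+(F)-\epsilon J)$ and the size of every circuit
for $F$ built from weak or strong MLP gates and binary monotone real gates are at least
$2^{m^{1-\delta}}$.
\end{theorem}

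Such functions were known to be hard for monotone circuits and for real monotone span programs
\cite{GKRS19}. To pass from one program to a circuit we adapt the triangle-dag argument of Garg,
G\"o\"os, Kamath and Sokolov \cite{GGKS20}. As a by-product, our formulas need $2^{N^{1-\delta}}$
lines in dag-like Lov\'asz--Schrijver with squares, even with real coefficients and semantic
cutting planes steps (Corollary~\ref{cor:ls}). Exponential lower bounds for dag-like
Lov\'asz--Schrijver with squares were announced earlier by Sheshadri \cite{Sheshadri26}. We have not
examined the proof or the parameters of that preprint, and we claim no priority for that system.

\paragraph{AI disclosure.} This paper, including its proofs, was written by an AI system.

\section{Preliminaries}

\subsection{Certificates and flattenings}

Let $c_A(\sigma)$ be the number of terms of $A$ satisfied by $\sigma\in\{0,1\}^N$. Then
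\[
   \chi(A)-\epsilon\cdot\chi(1)\;=\;\sum_{\sigma}\bigl(c_A(\sigma)-\epsilon\bigr)
   \prod_{i\leq N}x_i^{\sigma_i},
\]
where $x_i^0,x_i^1$ are formal variables. Given a bipartition of the Boolean variables, write
$\sigma=(x,y)$. The \emph{flattening} is the matrix $(c_A(x,y)-\epsilon)_{x,y}$. A $\SHAMC$ proof
is a monotone $\Sigma\Pi\Sigma$ formula for the displayed polynomial, and its size is the number of
product terms. In a formula of fan-in two, call a gate \emph{mixed} if variables from both sides
occur below it. The \emph{mixed-product depth} is the largest number of product gates with two
mixed children on any path.

\begin{prop}[{\cite[\S\S2.3--2.4]{Part26}}]\label{prop:part}
Suppose the flattening of $\chi(A)-\epsilon\cdot\chi(1)$ has nonnegative rank $r$. Then a monotone
$\Sigma\Pi\Sigma$ formula for this polynomial has at least $r$ product terms, and a monotone formula
of mixed-product depth $\kappa$ has at least $r^{1/2^{\kappa}}$ leaves.
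\end{prop}

\subsection{Notation and standard tools}

We write $a\otimes b$ for the matrix $a(x)b(y)$ and $\circ$ for the entrywise product. The
nonnegative rank $\rkp$ is the least number of summands $a\otimes b$ with $a,b\geq0$. It is
subadditive, and submultiplicative under $\circ$. Expectations are uniform unless indicated, and we
put $\langle P,P'\rangle:=\E[P\circ P']$ and $\|f\|_\ell:=(\E|f|^\ell)^{1/\ell}$. A \emph{density}
is a nonnegative function of mean one. We write $\dens(S)$ for the uniform measure of a set $S$.
For a sign vector $z$, we write $z^S:=\prod_{i\in S}z_i$. Logarithms are to base two.

We use Khintchine's inequality for the mean $\bar y$ of $m$ independent uniform signs,
\begin{equation}\label{eq:khintchine}
   \E\,\bar y^{\,2j}\;\leq\;(2j-1)!!\,m^{-j}\;\leq\;(2j/m)^{j}.
\end{equation}
We also use Kakutani's theorem: a correspondence from a nonempty compact convex subset of a
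Euclidean space to itself, with closed graph and nonempty convex values, has a fixed point.

\section{The lower bound at every shift}\label{sec:main}

\subsection{Setting}

Fix an integer $t\geq1$ and put $k:=8t$ and $g:=k+10$. Implicit constants may depend on $t$, and
$n$ is always sufficiently large.

Take an explicit family of simple cubic expanders $(V,E)$, for instance from \cite{Morgenstern94},
and identify $E$ with $[n]$. Thus there is a constant $0<h\leq3$ such that the edge boundary
satisfies $|\partial U|\geq h|U|$ whenever $|U|\leq|V|/2$. Fix charges $c_v\in\{\pm1\}$ with
product $-1$. An assignment $z\in\{\pm1\}^n$ \emph{violates} $v$ if $z^{\partial v}\neq c_v$. Since
$\prod_vz^{\partial v}=1$, every assignment violates some vertex. Put
\[
   D:=\lfloor h|V|/5\rfloor,\qquad d:=\lfloor D/(6g)\rfloor,\qquad R:=n^{d}.
\]
Then $\Omega(n)\leq D\leq n/2$ and $R=2^{\Theta(n\log n)}$. In particular every fixed positive
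power of $R$ eventually exceeds every $2^{O(n)}$.

We replace each edge variable by a parity of $k$ bits, addressed in a shared pool. Parity
substitution from a small pool goes back to Razborov \cite{Razborov16}; here the addresses are
variables too. Let $m$ be the least power of two with $m\geq n^{1+1/t}$, let $\Sigma:=[m]^k$ and
let $q:=m^k$. Rows are indexed by $x\in\Sigma^n$ and columns by $y\in Y:=\{\pm1\}^m$. For a tuple
$\beta$ of addresses, $y^\beta$ is the product of the addressed bits, with multiplicity. Define
\[
   z(x,y):=(y^{x_1},\dots,y^{x_n}),\qquad
   M(x,y):=\#\{v: z(x,y)\text{ violates }v\}\;\geq\;1 .
\]

The DNF $A$ has as variables the binary digits of $x$ and the bits of $y$, so
\[
   N=kn\log m+m=\Theta(n^{1+1/t}).
\]
It has one term for each vertex $v$, each value of $(x_i)_{i\in\partial v}$, and each assignment to
the addressed bits under which $v$ is violated. There are at most $|V|q^32^{3k}=N^{O(1)}$ terms,
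each of width $O(\log N)$. Each violated vertex contributes exactly one satisfied term. Hence $A$
is a tautology and its flattening at shift $\epsilon$ is $M-\epsilon J$.

Let $X\subseteq\Sigma^n$ be the set of rows whose $kn$ addresses are all distinct.

\subsection{The witness and the plan of the proof}

The witness comes from the usual pseudo-distribution for Tseitin formulas \cite{Grigoriev01}. Let
$\mathcal U$ be the family of sets $U\subseteq V$ with $|U|\leq|V|/2$ and $|\partial U|\leq D$, and
put
\[
   p(z):=\sum_{U\in\mathcal U}c^{U}z^{\partial U},\qquad W(x,y):=p(z(x,y)).
\]
Then $|W|\leq2^{|V|}\leq2^n$. For $I\subseteq[n]$ and $\tau\in\{\pm1\}^I$, expand the restriction of
$p$ to $z_I=\tau$ as $\sum_{S\subseteq[n]\setminus I}\hat p_\tau(S)z^S$, and write
$p_I(\tau):=\hat p_\tau(\emptyset)$ for its mean.

\begin{lem}[Local marginals]\label{lem:marginals}
Let $|I|\leq D$ and $\tau\in\{\pm1\}^I$.
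\begin{enumerate}
\item $p_I(\tau)$ is a nonnegative integer. It is $1$ if $I=\emptyset$, and it is $0$ if
$I=\partial v$ and $\tau$ violates $v$.
\item $|\hat p_\tau(S)|\leq2^n$ for all $S$, and $|\hat p_\tau(S)|\leq p_I(\tau)$ if
$|I|+|S|\leq D$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal U_I:=\{U\in\mathcal U:\partial U\subseteq I\}$. By expansion its members have size at
most $D/h\leq|V|/5$, so it is a group under symmetric difference. The number $p_I(\tau)$ is the sum
over this group of the character $U\mapsto c^U\tau^{\partial U}$, so it is $0$ or $|\mathcal U_I|$.
For $I=\emptyset$ the group is trivial. If $\tau$ violates $v$, the character is $-1$ at $\{v\}$.
This proves (1).

The first bound in (2) follows from $|p|\leq2^n$. For the second,
$\hat p_\tau(S)=\E_{\sigma\in\{\pm1\}^S}[\,p_{I\cup S}(\tau,\sigma)\sigma^S]$, and the numbers
$p_{I\cup S}(\tau,\sigma)$ are nonnegative with mean $p_I(\tau)$.
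\end{proof}

A \emph{restriction} is a pair $\rho=(I,\alpha)$ with $|I|\leq D$ and $\alpha\in\Sigma^I$. Its
\emph{width} is $|I|$. Together with $\tau\in\{\pm1\}^I$ it defines a \emph{cell}
$X_\rho\times Y_{\rho,\tau}$, where
\[
   X_\rho:=\{x\in\Sigma^n:x_I=\alpha\},\qquad
   Y_{\rho,\tau}:=\{y:y^{\alpha_i}=\tau_i\text{ for all }i\in I\}.
\]
On this cell $z_I=\tau$. For fixed $\rho$ the sets $Y_{\rho,\tau}$ partition $Y$. Since
$q\leq2^kn^{k+8}$,
\begin{equation}\label{eq:cells}
   \#\{\text{cells of width at most }w\}\;\leq\;(1+2qn)^w\;\leq\;n^{gw}.
\end{equation}

\begin{definition}[Null rank]
A cell is \emph{null} if $p_I(\tau)=0$, and \emph{live} otherwise, in which case $p_I(\tau)\geq1$.
A \emph{null term} is a real matrix $a\otimes b$, of any signs, supported in a null cell. The
\emph{null rank} $\rkz(Z)$ is the least number of null terms with sum $Z$.
\end{definition}

Matrices on a subrectangle are extended by zero. Note that
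$\rkz(K\circ Z)\leq\mathrm{rank}(K)\,\rkz(Z)$. By Lemma~\ref{lem:marginals}(1), $M$ is a sum of
indicators of distinct null cells of width three, so
\begin{equation}\label{eq:M-null}
   \rkz(M)\leq n^{3g}\leq R .
\end{equation}

We will show that a matrix $\epsilon J+P'$ with $\rkp(P')\leq R$ cannot also have null rank at most
$R$. Section~\ref{sec:spread} shows that $W$ gives a spread term in a live cell a score of about
half its mass or more. Section~\ref{sec:null} shows that $W$ gives almost no score to a matrix of
small null rank and moderate norm.

To get a contradiction we need a single matrix to which both statements apply. Two operations keep
both ranks small: rescaling rows and columns, and deleting the part of a term that lies in a null
cell. Rescaling can make all row sums equal and all column sums equal, which controls the norm.
Deletion can move the mass onto live cells. But each operation may undo the effect of the other, so
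in Section~\ref{sec:fixed} we choose them simultaneously.

\subsection{Spread terms}\label{sec:spread}

A function $a:\Sigma^n\to\R_{\geq0}$ is \emph{$\rho$-spread}, for $\rho=(I,\alpha)$, if it vanishes
outside $X_\rho$ and
\begin{equation}\label{eq:spread}
   \sum_{x:\,x_S=\beta}a(x)\;\leq\;(n/q)^{|S|}\sum_xa(x)
   \qquad\text{for all }S\subseteq[n]\setminus I,\ \beta\in\Sigma^S .
\end{equation}
These functions form a polyhedral cone. We say \emph{weakly $\rho$-spread} if \eqref{eq:spread}
holds with an extra factor $2$ on the right. A set is $\rho$-spread if its indicator is. Part (1)
of the next lemma is the standard density-restoring step of \cite{GLMWZ16}.

\begin{lem}[Spread sets]\label{lem:spread}
\leavevmode
\begin{enumerate}
\item Let $w\leq D$. Every $X'\subseteq\Sigma^n$ with $\dens(X')\geq n^{-w}$ has a subset $X''$ with
$\dens(X'')\geq q^{-w}$ that is $\rho$-spread for some $\rho$ of width at most $w$.
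\item $\dens(X)\geq2^{-n}$, and every subset of $X$ with at least $|X|/2$ elements is spread for the
empty restriction.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $I$ maximal such that, for some $\alpha$, at least a fraction $(n/q)^{|I|}$ of $X'$
satisfies $x_I=\alpha$. Let $X''$ be this part of $X'$. Maximality gives \eqref{eq:spread}. From
$q^{-|I|}\geq\dens(X'')\geq n^{-w}(n/q)^{|I|}$ we get $|I|\leq w$, and then
$\dens(X'')\geq q^{-w}$.

(2) For large $n$ we have $(1-kn/m)^k\geq1/2$, so $\dens(X)\geq(1-kn/m)^{kn}\geq2^{-n}$. The
fraction of $X$ with $x_S=\beta$ is at most $(m-kn)^{-k|S|}\leq(2/q)^{|S|}$. Passing to a subset of
at least half the size at most doubles this fraction, and $2(2/q)^{|S|}\leq(n/q)^{|S|}$ for
$S\neq\emptyset$.
\end{proof}

\begin{lem}[Score of a spread term]\label{lem:positive}
Let $\rho=(I,\alpha)$ have width at most $D/2$. Let $a$ be a weakly $\rho$-spread density, and let
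$b\leq n^n$ be a density supported in $Y_{\rho,\tau}$. Then
\[
   \langle W,a\otimes b\rangle\;\geq\;\tfrac12\,p_I(\tau)-\tfrac1n .
\]
\end{lem}

\begin{proof}
For $S\subseteq[n]\setminus I$ of size $s\geq1$ put $\gamma_S:=\E[a(x)b(y)\,z(x,y)^S]$. We first
show that $|\gamma_S|\leq n^{-2s}$.

Write $\gamma_S=\E_y[b(y)f(y)]$, where $f(y):=\sum_{\beta\in\Sigma^S}\pi(\beta)y^\beta$ and $\pi$ is
the law of $x_S$ under $a$. We have $0\leq\pi(\beta)\leq2n^sq^{-s}$, and
$q^{-s}\sum_\beta y^\beta=\bar y^{\,ks}$. Every monomial in $y$ has expectation $0$ or $1$. So for
even $\ell$ we may expand $f^\ell$ and compare term by term, which with \eqref{eq:khintchine} gives
\[
   \|f\|_\ell\;\leq\;2n^s\,\bigl\|\bar y^{\,ks}\bigr\|_\ell\;\leq\;2n^s\,(ks\ell/m)^{ks/2}.
\]
Let $\ell$ be the least even integer with $\ell\geq(n\log n)/s$. Then $n^{n/\ell}\leq2^s$ and
$s\ell\leq2n\log n$. By Jensen's inequality, $m\geq n^{1+1/t}$ and $k=8t$,
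\[
   |\gamma_S|\;\leq\;\bigl(\E[b\,f^\ell]\bigr)^{1/\ell}\;\leq\;2^s\|f\|_\ell
   \;\leq\;\bigl(4n\,(2k\log n)^{k/2}\,n^{-4}\bigr)^s\;\leq\;n^{-2s}.
\]

Hence $\sum_{|S|=s}|\gamma_S|\leq n^{-s}$. Since $z_I=\tau$ on the support of $a\otimes b$, the
score equals $p_I(\tau)+\sum_{S\neq\emptyset}\hat p_\tau(S)\gamma_S$. By
Lemma~\ref{lem:marginals}(2), the sets with $|S|\leq D/2$ contribute at most $(2/n)\,p_I(\tau)$ in
absolute value. The other sets contribute at most $2^n\cdot2n^{-D/2}\leq1/n$.
\end{proof}

\subsection{Matrices of small null rank}\label{sec:null}

On a null cell, $p$ has no low-degree part. Multiplying by the parity of all variables turns this
into an upper bound on degree, and hence on rank, as in \cite{PR17,PR18}.

\begin{lem}[Score of a null matrix]\label{lem:null}
If $Z$ vanishes outside $X\times Y$ and $\rkz(Z)\leq T$, then
$|\langle W,Z\rangle|\leq n^{-3D}\sqrt T\,\|Z\|_2$.
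\end{lem}

\begin{proof}
Put $H:=m/n\geq n^{1/t}$, $B(x,y):=z(x,y)^{[n]}$ and $Z':=Z\circ W\circ B$. Then
$\langle W,Z\rangle=\langle Z',B\rangle$ and $\|Z'\|_2\leq2^n\|Z\|_2$.

Consider a null cell given by $\rho=(I,\alpha)$ and $\tau$. By Lemma~\ref{lem:marginals}(2),
$\hat p_\tau(S)=0$ for $|S|\leq D-|I|$. So on this cell
\[
   W\circ B\;=\;\tau^I\sum_{|S|>D-|I|}\hat p_\tau(S)\,z^{[n]\setminus(I\cup S)} .
\]
Each monomial here has degree less than $n-D$ in $z$. For fixed $x$ the right side is therefore a
polynomial of degree at most $k(n-D)$ in $y$. Such polynomials span a space of dimension at most
$(em/(k(n-D)))^{k(n-D)}\leq H^{k(n-D)}$, because $k(n-D)\geq4n$. If $a\otimes b$ is a null term,
every row of $(a\otimes b)\circ W\circ B$ is $b$ times such a polynomial. Thus all rows of $Z'$ lie
in one space $\mathcal V\subseteq\R^Y$ with $\dim\mathcal V\leq TH^{k(n-D)}$.

Let $\Pi$ be the orthogonal projection onto $\mathcal V$. For $x\in X$, the row $B_x$ is the
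character $y^{\Lambda}$, where $\Lambda$ is the set of $kn$ addresses in $x$. Each $\Lambda$ arises
from at most a fraction $(kn)!/m^{kn}\leq(k/H)^{kn}$ of $\Sigma^n$. The characters form an
orthonormal basis, so $\sum_\Lambda\|\Pi y^\Lambda\|_2^2=\dim\mathcal V$. By Cauchy--Schwarz,
\[
   |\langle Z',B\rangle|
   \;\leq\;\|Z'\|_2\Bigl(\E_x\bigl[\mathbf 1_X(x)\,\|\Pi B_x\|_2^2\bigr]\Bigr)^{1/2}
   \;\leq\;2^n\|Z\|_2\,\sqrt T\,k^{kn/2}H^{-kD/2}.
\]
Finally $H^{-kD/2}\leq n^{-4D}$ and $2^nk^{kn/2}\leq n^D$.
\end{proof}

\subsection{Rescaling and deleting at a fixed point}\label{sec:fixed}

We need a decomposition into spread functions that varies well with its input. Fix a nonempty set
$X_0\subseteq\Sigma^n$. In this subsection $\rho$ ranges over the restrictions of width at most
$3d$. Let $\Theta$ be the polytope of families $\theta=(\theta_\rho)$ of functions
$X_0\to[0,1]$ such that $\theta_\rho$ vanishes outside $X_\rho$ and $\sum_\rho\theta_\rho\leq1$.
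Given $a:X_0\to\R_{\geq0}$, consider those $\theta\in\Theta$ for which every $\theta_\rho a$ is
$\rho$-spread. Let $\Opt(a)$ be the set of those that maximise
$\sum_\rho\sum_x\theta_\rho(x)a(x)$.

\begin{lem}[Optimal packings]\label{lem:packing}
The correspondence $a\mapsto\Opt(a)$ has nonempty convex values and closed graph. If
$\theta\in\Opt(a)$, then the support of the \emph{residue} $(1-\sum_\rho\theta_\rho)\,a$ has uniform
measure less than $R^{-3}$.
\end{lem}

\begin{proof}
For fixed $a$ we maximise a linear function over a polytope containing $0$, so $\Opt(a)$ is nonempty
and convex. Substituting $a_\rho=\theta_\rho a$ shows that the optimal value is
\[
   \max\Bigl\{\sum_\rho\sum_xa_\rho(x)\;:\;a_\rho\text{ is $\rho$-spread},\ \sum_\rho a_\rho\leq a\Bigr\}.
\]
This linear program is feasible and bounded, and $a$ occurs only in its right-hand side. By duality
its value is a minimum of finitely many linear functions of $a$, and so is continuous. Feasibility
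of $\theta$ is a closed condition on $(a,\theta)$. Hence the graph is closed.

If the support of the residue had measure at least $R^{-3}=n^{-3d}$, it would contain a nonempty
$\rho$-spread set by Lemma~\ref{lem:spread}(1). Adding a small multiple of its indicator to $a_\rho$
would increase the value.
\end{proof}

Section~\ref{sec:dag} needs the next result on subrectangles, so we prove it in that form.

\begin{definition}[Test rectangle]
A \emph{test rectangle} is a set $X_0\times Y_0\subseteq X\times Y$ that lies in a live cell
$X_{\rho_0}\times Y_{\rho_0,\tau_0}$ of width at most $D/2$, such that $X_0$ is $\rho_0$-spread and
$\dens(X_0),\dens(Y_0)\geq1/R$.
\end{definition}

\begin{prop}[Positive matrices are not null]\label{prop:core}
Let $P=\epsilon J+P'$ be a matrix on a test rectangle, where $\epsilon>0$ and $P'$ is nonnegative
with $\rkp(P')\leq R$. Then $\rkz(P)>R$.
\end{prop}

\begin{proof}
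Let the rectangle be $X_0\times Y_0$. Write $P'=\sum_{j\leq r}a_j\otimes b_j$ with $a_j,b_j\geq0$
and $r\leq R$, and suppose that $\rkz(P)\leq R$. By \eqref{eq:cells} there are at most $R^{3g}$
cells of width at most $3d$.

\medskip\noindent\emph{Step 1: the fixed point.}
For $\theta=(\theta_1,\dots,\theta_r)\in\Theta^r$ put
\begin{equation}\label{eq:delete}
   P_\theta\;:=\;P-\sum_{j\leq r}\ \sum_{(\rho,\tau)\text{ null}}
   (\theta_{j,\rho}a_j)\otimes(b_j\mathbf 1_{Y_{\rho,\tau}}).
\end{equation}
The sets $Y_{\rho,\tau}$ partition $Y$ for each $\rho$, so we also have
\begin{equation}\label{eq:keep}
   P_\theta\;=\;\epsilon J+\sum_{j\leq r}\Bigl(1-\sum_\rho\theta_{j,\rho}\Bigr)a_j\otimes b_j
   +\sum_{j\leq r}\ \sum_{(\rho,\tau)\text{ live}}
   (\theta_{j,\rho}a_j)\otimes(b_j\mathbf 1_{Y_{\rho,\tau}}).
\end{equation}
In particular every entry of $P_\theta$ is at least $\epsilon$.

Let $u$ and $u'$ range over the probability vectors on $X_0$ and $Y_0$. Let $\bar u$ and $\bar u'$
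be the probability vectors with
\[
   \bar u(x)\propto\frac1{(P_\theta u')(x)},\qquad
   \bar u'(y)\propto\frac1{(P_\theta^{\mathsf T}u)(y)} .
\]
They are continuous in $(u,u',\theta)$, since the denominators are at least $\epsilon$. By
Lemma~\ref{lem:packing}, Kakutani's theorem applies to
\[
   (u,u',\theta)\;\longmapsto\;\{\bar u\}\times\{\bar u'\}\times\prod_{j\leq r}\Opt(ua_j).
\]
Take a fixed point. Then $\theta_j\in\Opt(ua_j)$ for all $j$, and $(u\otimes u')\circ P_\theta$ has
constant row sums on $X_0$ and constant column sums on $Y_0$. Extend this matrix by zero and
normalise it to a density $\mu$ on $\Sigma^n\times Y$. Then
\begin{equation}\label{eq:balanced}
   \E_y\,\mu(x,y)=\frac{\mathbf 1_{X_0}(x)}{\dens(X_0)}\leq R,\qquad
   \E_x\,\mu(x,y)=\frac{\mathbf 1_{Y_0}(y)}{\dens(Y_0)}\leq R .
\end{equation}
From now on we need no information about the size of $\epsilon$.

\medskip\noindent\emph{Step 2: the score is small.}
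By \eqref{eq:delete} and \eqref{eq:keep}, both $\rkz(\mu)$ and $\rkp(\mu)$ are at most
$1+R+R^{3g+1}\leq R^{4g}$. If $a,b\geq0$ and $a\otimes b\leq\mu$, then \eqref{eq:balanced} gives
\[
   \|a\otimes b\|_2^2\;\leq\;(\max a\cdot\E b)(\max b\cdot\E a)\;\leq\;R^2 .
\]
So $\|\mu\|_2\leq R^{4g+1}\leq R^{5g}$. By Lemma~\ref{lem:null} and $R^{6g}\leq n^D$,
\begin{equation}\label{eq:small}
   |\langle W,\mu\rangle|\;\leq\;n^{-3D}R^{7g}\;=\;o(1).
\end{equation}

\medskip\noindent\emph{Step 3: the score is large.}
Call the mean of a nonnegative matrix its \emph{mass}. After rescaling, \eqref{eq:keep} writes $\mu$
as a sum of three kinds of rank-one matrices:
\begin{itemize}
\item the \emph{floor} $\Phi$, a multiple of $u\otimes u'$, whose mass we call $\lambda$;
\item $r$ \emph{residual terms}, whose row factors are the residues of the functions $ua_j$;
\item \emph{pieces}, each supported in a live cell $(\rho,\tau)$ and having the $\rho$-spread row
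factor $\theta_{j,\rho}ua_j$.
\end{itemize}
Using any member of $\Opt(u)$, split the floor in the same way into one residual term and pieces.
The pieces of the floor may lie in live or null cells.

A residual term is at most $\mu$ and is supported on a set of rows of measure less than $R^{-3}$.
By \eqref{eq:balanced} its mass is at most $R^{-2}$. Call a piece \emph{light} if its mass is less
than $R^{-5g}$. There are at most $R^{4g}$ pieces. So the residual terms and the light pieces
together have mass at most $(R+1)R^{-2}+R^{-g}\leq3/R$. As $|W|\leq2^n$, any collection of them has
score $o(1)$ in absolute value.

Every other piece is $\omega\,a\otimes b$ for densities $a,b$ and some $\omega\geq R^{-5g}$. By
\eqref{eq:balanced}, $b\leq R/\omega\leq R^{6g}\leq n^n$. Since $3d\leq D/2$,
Lemma~\ref{lem:positive} applies. The piece scores at least $\omega(\frac12-\frac1n)$ if its cell
is live, and at least $-\omega/n$ in any case. Summing gives
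\[
   \langle W,\mu-\Phi\rangle\;\geq\;\tfrac12(1-\lambda)-o(1),\qquad
   \langle W,\Phi\rangle\;\geq\;-o(1).
\]
If $\lambda\leq\frac12$, it follows that $\langle W,\mu\rangle\geq\frac14-o(1)$.

If $\lambda>\frac12$, write $\Phi=\lambda\,a\otimes b$ with densities $a,b$. By
\eqref{eq:balanced}, $a\leq2\cdot\mathbf 1_{X_0}/\dens(X_0)$, so $a$ is weakly $\rho_0$-spread.
Likewise $b\leq2R\leq n^n$, and $b$ is supported in $Y_{\rho_0,\tau_0}$. This cell is live, so
Lemma~\ref{lem:positive} gives $\langle W,\Phi\rangle\geq\lambda/2-1/n$. Hence
$\langle W,\mu\rangle\geq\frac12-o(1)$.

Both cases contradict \eqref{eq:small}. All the $o(1)$ terms depend only on $n$ and $t$, so the
threshold for $n$ does not depend on $P$ or $\epsilon$.
\end{proof}

\subsection{The lower bound}

\begin{theorem}[Uniform flattening bound]\label{thm:main}
For all sufficiently large $n$ and every $\epsilon>0$ such that $M-\epsilon J$ is nonnegative,
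\[
   \rkp(M-\epsilon J)\;>\;R\;=\;2^{\Omega(n\log n)} .
\]
The same holds for the submatrix of $M$ on $X\times Y$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:marginals}(1) and~\ref{lem:spread}(2), $X\times Y$ is a test rectangle for the
empty restriction. On it $M=\epsilon J+(M-\epsilon J)$, and $\rkz(M)\leq R$ by \eqref{eq:M-null}. So
Proposition~\ref{prop:core} rules out $\rkp(M-\epsilon J)\leq R$.
\end{proof}

\begin{corollary}[$\AMC$ lower bounds]\label{cor:amc}
Let $\delta\geq1/(t+1)$ and let $N$ be sufficiently large. Whatever its shift, every $\SHAMC$ proof
of $A$ has size at least $2^{N^{1-\delta}}$. Every formula certificate for $A$ of mixed-product
depth $\kappa$ with respect to the bipartition $(x,y)$ has at least $2^{N^{1-\delta}/2^\kappa}$
leaves. In particular it has at least $2^{N^\delta}$ leaves if $\kappa\leq(1-2\delta)\log N$.
\end{corollary}

\begin{proof}
We have $N^{1-\delta}=O(n)$. Apply Theorem~\ref{thm:main} and Proposition~\ref{prop:part}.
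\end{proof}

\begin{remark}[The planted family]\label{rem:planted}
Take as base instance the Tseitin system with each edge variable replaced by a parity of $k$ new
variables. The rows in $X$ are the injections of these $kn$ variables into $[m]$, and $M$ counts the
violated constraints of the planted copy. This is the valid slice of Part's planted DNF
\cite[\S4.4]{Part26} for that base. So his DNF, with this base, is also hard at every shift.
\end{remark}

\section{Lower bounds for circuits of linear programs}\label{sec:dag}

Proposition~\ref{prop:core} allows matrices of any scale, on any test rectangle. We can therefore
apply it once at each step of a long derivation. In this section all matrices are indexed by
$X\times Y$ or by a subrectangle.

\subsection{Refutations of bounded rank}

A \emph{line} is a real matrix $L(x,y)=f(x)+f'(y)$, read as the assertion $L\geq0$.

\begin{definition}\label{def:refutation}
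A \emph{refutation of length $s$ and rank $r$} is a sequence of lines $L_0=J,L_1,\dots,L_s$ such
that $L_s<0$ everywhere and each $L_i$ with $i\geq1$ satisfies one of the following.
\begin{itemize}
\item[(A)] There is a map $x\mapsto v(x)\in V$ such that $z(x,y)$ violates $v(x)$ whenever
$L_i(x,y)<0$.
\item[(B)] There are $j,l<i$ such that, wherever $L_i$ is negative, so is $L_j$ or $L_l$.
\item[(C)] $L_i=\sum_{j,l<i}K_{jl}\circ L_j\circ L_l$ for nonnegative matrices $K_{jl}$ with
$\sum_{j,l}\rkp(K_{jl})\leq r$.
\end{itemize}
\end{definition}

Put $d':=\lfloor d/(3g)\rfloor$ and $Q:=n^{d'}$. Then $Q=2^{\Omega(n\log n)}$ and $Q^{3g}\leq R$.
Call a line \emph{safe} on a rectangle if the rectangle contains no test rectangle on which the line
is everywhere negative. The next lemma plays the role of the triangle lemma of \cite{GGKS20}.

\begin{lem}[Blocks of a safe line]\label{lem:blocks}
Let $L$ be safe on $X'\times Y'\subseteq X\times Y$. One can delete a set of measure at most $1/Q$
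from each of $X'$ and $Y'$, and partition the remaining rectangle into at most $Q^g$ rectangles,
called \emph{blocks}, such that each block lies in a null cell or has $L\geq0$ throughout.
Consequently, on the remaining rectangle,
\[
   L=L^++L^0,\qquad L^+\geq0,\qquad\rkp(L^+)\leq2Q^g,\qquad\rkz(L^0)\leq2Q^g .
\]
\end{lem}

\begin{proof}
Write $L=f(x)+f'(y)$, and consider only restrictions of width at most $d'$. By \eqref{eq:cells} they
give at most $Q^g$ cells. Let $\phi_\rho$ be the minimum of $\max_{X_0}f$ over all $\rho$-spread
sets $X_0\subseteq X'$ with $\dens(X_0)\geq1/R$. If there is no such set, put $\phi_\rho:=\infty$.

Delete $x\in X'$ if $f(x)<\phi_\rho$ for every $\rho$ with $x\in X_\rho$. Suppose the deleted rows
had measure at least $1/Q$. By Lemma~\ref{lem:spread}(1) they would contain a $\rho$-spread set of
measure at least $q^{-d'}\geq1/R$. On this set $f<\phi_\rho$, contrary to the definition of
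$\phi_\rho$.

For each live cell $(\rho,\tau)$ with $\phi_\rho<\infty$, delete the columns
$y\in Y'\cap Y_{\rho,\tau}$ with $f'(y)<-\phi_\rho$. They have measure less than $1/R$. Otherwise,
with a set $X_0$ attaining $\phi_\rho$, they would form a test rectangle on which $L<0$. In total
the deleted columns have measure at most $Q^g/R\leq1/Q$.

Assign each remaining row $x$ to one $\rho$ with $x\in X_\rho$ and $f(x)\geq\phi_\rho$. The block
$(\rho,\tau)$ consists of the rows assigned to $\rho$ and the remaining columns in $Y_{\rho,\tau}$.
If its cell is live, then $f\geq\phi_\rho$ and $f'\geq-\phi_\rho$ on the block, so
$L=(f-\phi_\rho)+(f'+\phi_\rho)$ is nonnegative there, with nonnegative rank at most two. If its
cell is null, then $L$ restricted to the block is a sum of two null terms.
\end{proof}

\begin{theorem}[Refutation lower bound]\label{thm:dag}
Every refutation of length $s$ and rank $r$ has $\max\{s,r\}>\sqrt Q=2^{\Omega(n\log n)}$.
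\end{theorem}

\begin{proof}
Suppose $s,r\leq\sqrt Q$. Start from the rectangle $X\times Y$, on which $L_0$ has a single
nonnegative block. For $i=1,\dots,s$ we show that $L_i$ is safe on the current rectangle, and then
shrink the rectangle by Lemma~\ref{lem:blocks}. The blocks and decompositions of earlier lines
restrict to the smaller rectangle.

Assume that $L_i<0$ on a test rectangle $X_0\times Y_0$ inside the current one. We work on
$X_0\times Y_0$ and contradict Proposition~\ref{prop:core} in each of the three cases.

\emph{Case (A).} Partition the rows according to $v(x)$ and $x_{\partial v(x)}$. Each part, times
$Y_0$, is partitioned by the value of $z_{\partial v(x)}$ into rectangles lying in null cells of
width three. Hence $\rkz(J)\leq n^{3g}\leq R$. This contradicts the proposition with $P=J$.

\emph{Case (B).} Intersect the blocks of $L_j$ with those of $L_l$. At a point of a nonempty
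intersection, one of the two lines is negative, so one of the two blocks lies in a null cell. Hence
$\rkz(J)\leq Q^{2g}\leq R$, and we have the same contradiction.

\emph{Case (C).} Write $L_i=f+f'$, with maxima $f_*$ on $X_0$ and $f'_*$ on $Y_0$. Then
$\epsilon:=-f_*-f'_*$ is positive, and $-L_i=\epsilon J+(f_*-f)+(f'_*-f')$. Substituting the
decompositions of the earlier lines into (C) gives
\[
   \epsilon J+(f_*-f)+(f'_*-f')+\sum_{j,l}K_{jl}\circ L_j^+\circ L_l^+
   \;=\;-\sum_{j,l}K_{jl}\circ\bigl(L_j^0\circ L_l+L_j^+\circ L_l^0\bigr).
\]
The left side is $\epsilon J$ plus a matrix of nonnegative rank at most $2+4rQ^{2g}\leq R$. The right
side has null rank at most $8rQ^{2g}\leq R$. This again contradicts the proposition.

So all the lines are safe. In total we deleted measure at most $Q^{-1/2}\leq2^{-n-1}$ from each
side. By Lemma~\ref{lem:spread}(2) the final rectangle is a test rectangle for the empty
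restriction. But $L_s$ is both safe and negative on it, a contradiction.
\end{proof}

\subsection{Monotone linear programming circuits}

Following \cite{OP19}, an \emph{MLP gate} maps a real input vector $\nu$ to
\[
   \max\{(c+C\nu)^{\mathsf T}\xi\;:\;G\xi\leq b+B\nu,\ \xi\geq0\},
\]
where all data are real and the matrices $B,C$ are nonnegative. The gate is \emph{weak} if $B=0$ or
$C=0$. The general, \emph{strong}, gate has no such restriction. By duality this form also covers
the minimisation gates. We consider circuits of MLP gates and arbitrary monotone real gates of
fan-in two. A circuit computes a Boolean function if, on every input, all its programs have finite
optima and its output is positive exactly when the input is accepted. Its size is the number of
nodes plus the total number of inputs, variables and constraints of its MLP gates.

Let $F$ have one input bit for each equation $y^S=\pm1$ with $S\subseteq[m]$ and $|S|=3k$. It accepts
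if the selected equations have no common solution in $\{\pm1\}^m$. This function is monotone, has
$m^{O(1)}$ inputs, and is computable in polynomial time by Gaussian elimination.

\begin{corollary}[Monotone linear programs]\label{cor:mlp}
We have $\rkp(M_+(F)-\epsilon J)>R$ for every $\epsilon>0$ for which this matrix is nonnegative.
Every circuit as above that computes $F$ has size $2^{\Omega(n\log n)}$. For large $n$ both bounds
exceed $2^{m^{t/(t+1)}}$.
\end{corollary}

\begin{proof}
A row $x\in X$ gives an accepted input, consisting of the $|V|$ distinct equations
$\prod_{i\in\partial v}y^{x_i}=c_v$. A column $y$ gives a rejected input, consisting of all the
equations that $y$ satisfies. The entry of $M_+(F)$ at this pair is $M(x,y)$. So the first claim
follows from Theorem~\ref{thm:main}.

Given a circuit, attach to each node the line
\[
   L(x,y):=(\text{its value on the input of }y)-(\text{its value on the input of }x),
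\]
and list these lines in topological order. The output line is negative everywhere. The line of an
input bit is negative only if its equation belongs to $x$ and is violated by $y$, so it satisfies
(A). The line of a binary monotone gate satisfies (B).

Consider an MLP gate, with input vectors $\nu$ on $x$ and $\nu'$ on $y$. Let $\xi=\xi(x)$ be an
optimal primal solution at $\nu$. Let $\eta=\eta(y)\geq0$ be an optimal dual solution at $\nu'$, so
that $G^{\mathsf T}\eta\geq c+C\nu'$. Then
\begin{align*}
   L&=\eta^{\mathsf T}(b+B\nu')-(c+C\nu)^{\mathsf T}\xi\\
    &=\eta^{\mathsf T}(b+B\nu-G\xi)+(G^{\mathsf T}\eta-c-C\nu')^{\mathsf T}\xi
      +(B^{\mathsf T}\eta+C^{\mathsf T}\xi)^{\mathsf T}(\nu'-\nu).
\end{align*}
The first two summands are inner products of a nonnegative vector depending on $x$ with a
nonnegative vector depending on $y$. Together they form $K_{00}$, whose nonnegative rank is at most
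the number of constraints plus the number of variables. The coordinates of $\nu'-\nu$ are earlier
lines, and each has a coefficient of nonnegative rank at most two. So $L$ satisfies (C).

We obtain a refutation whose length and rank are at most twice the size of the circuit.
Theorem~\ref{thm:dag} completes the proof.
\end{proof}

\subsection{Lov\'asz--Schrijver refutations}

Consider refutations of the CNF $\neg A$ by affine inequalities $\ell\geq0$ with real coefficients,
in the $N$ variables taken as $0/1$-valued. The initial inequalities express the clauses and say
that each variable lies in $[0,1]$. The last inequality is $-1\geq0$. One may derive $\ell\geq0$ in
either of two ways:
\begin{enumerate}
\item on the Boolean cube, $\ell$ equals a nonnegative combination of $1$, earlier lines, products of
two earlier lines, and squares of affine forms;
\item on the Boolean cube, $\ell\geq0$ follows from two earlier lines.
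\end{enumerate}
The first rule includes the dag-like systems $\mathsf{LS}$ and $\mathsf{LS}_+$ \cite{GHP02}, with only
their linear lines counted. The second includes cutting planes.

\begin{corollary}\label{cor:ls}
Every such refutation of $\neg A$ has $2^{\Omega(n\log n)}$ lines.
\end{corollary}

\begin{proof}
Restricted to $X\times Y$, each affine form is a line in our sense. The initial inequalities satisfy
(A), and the second rule is (B). In the first rule, the squares add up to a positive semidefinite
quadratic form, which is a sum of at most $N+1$ squares. Each of these has nonnegative rank
$O(N^2\log N)$ by Lemma~\ref{lem:squares}. So a refutation with $s$ lines has rank at most
$(s+1)^2+O(N^3\log N)$, and Theorem~\ref{thm:dag} applies.
\end{proof}

\section{Conclusion and open problems}

At depth three and at bounded mixed-product depth, $\AMC$ lower bounds no longer require an
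assumption on the shift. The following questions remain.

\paragraph{1. Unrestricted certificates.}
Our proof uses one bipartition of the variables. It gives no bound for general $\AMC$ circuits, or
for depth-four formulas whose products mix the two sides many times.

\paragraph{2. The exponent.}
Is there a family with $O(N)$ terms of constant width that needs depth-three size $2^{\Omega(N)}$ at
every shift? Part's index lift of Tseitin with a constant-size gadget is a candidate. Our
Lemma~\ref{lem:positive} needs a gadget that grows with $n$.

\paragraph{3. Semidefinite rank.}
Can the bounds of \cite{KL26,OpenAI26} be made uniform in the shift? Lemma~\ref{lem:null} makes no
use of nonnegativity. What is missing is an analogue of Lemma~\ref{lem:packing} for positive
semidefinite factors.

\paragraph{4. Matchings.}
Does the matrix $|\partial U\cap H|-\epsilon$, indexed by the odd vertex sets $U$ and the perfect
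matchings $H$ of a complete graph, have superpolynomial nonnegative rank for every $\epsilon>0$?

\appendix

\section{The nonnegative rank of a squared affine form}

We combine the reflection technique of \cite{FRT12,Hrubes12} with iterated Diophantine approximation
in the manner of Frank and Tardos \cite{FT87}.

\begin{lem}\label{lem:squares}
For $c\in\R^N$ let $Z_c:=\{c^{\mathsf T}\sigma:\sigma\in\{-1,0,1\}^N\}$. The matrix
$((a-b)^2)_{a,b\in Z_c}$ has nonnegative rank $O(N^2\log N)$. Hence so does the square of any real
affine form in $N$ Boolean variables, under any bipartition of the variables.
\end{lem}

\begin{proof}
For real $\gamma$, writing $a_+:=\max\{a,0\}$, we have
\[
   (a-b)^2=\bigl(|a-\gamma|-|b-\gamma|\bigr)^2+4(a-\gamma)_+(\gamma-b)_++4(\gamma-a)_+(b-\gamma)_+ .
\]
So \emph{folding} all points by $a\mapsto|a-\gamma|$ costs two nonnegative rank-one terms. We show
that $O(N\log N)$ folds reduce $c$ to a vector of smaller support. The first claim follows by
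induction, since the matrix is zero for $c=0$.

Scale $c$ so that $\max_i|c_i|=1$. By Dirichlet's theorem on simultaneous approximation, there is an
integer $1\leq u\leq(4N)^N$ such that $uc$ is an integer vector plus a vector $c'$ with
$\max_i|c'_i|\leq1/(4N)$. If $c_i\in\{0,\pm1\}$ then $c'_i=0$. So $c'$ has smaller support than $c$.

Every point of $uZ_c$ has the form $j+\zeta$, where $j$ is an integer with $|j|\leq2^\ell$ for some
$\ell=O(N\log N)$, and $\zeta\in Z_{c'}$ satisfies $|\zeta|\leq1/4$. A fold at an integer $\gamma$
sends $j+\zeta$ to $|j-\gamma|\pm\zeta$, and $Z_{c'}=-Z_{c'}$. After folding at
$0,2^{\ell-1},2^{\ell-2},\dots,1$, the integer part is $0$ or $1$. A last fold at $1/2$ puts every
point in $1/2+Z_{c'}$. The remaining matrix is then obtained from the matrix for $c'$ by selecting
and repeating rows and columns.

Finally, an affine form can be written as $a(x)-b(y)$ with $a(x),b(y)\in Z_c$, where
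$c\in\R^{N+1}$ lists its coefficients.
\end{proof}

\end{document}
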